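# Boundary Moufang trees are algebraic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Moufang set at infinity of a locally finite tree, with closed root groups, comes from a simple algebraic group of relative rank one over a non-Archimedean local field. No assumption is made on the structure of the root groups or on the characteristic. Consequently, a closed non-compact boundary-transitive group of tree automorphisms has closed contraction groups if and only if its simple normal subgroup is algebraic.

## 1. Introduction

Let $\mathcal T$ be a locally finite tree in which every vertex has degree at least 3. A *system of root groups* is a family $(U_\xi)_{\xi\in\partial\mathcal T}$ of closed subgroups of $\operatorname{Aut}(\mathcal T)$ such that each $U_\xi$ fixes $\xi$, acts regularly on $\partial\mathcal T\setminus\{\xi\}$, and permutes the family by conjugation. Thus $\partial\mathcal T$ is a Moufang set. Let $G^\dagger$ be the group generated by the $U_\xi$.

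Rank one simple algebraic groups over local fields give examples. The converse was known in two cases.

* Caprace and De Medts [CDM] proved it for **torsion-free** root groups, using the theory of $p$-adic analytic groups.
* Caprace and Grüninger [CG] proved it for **abelian** root groups, using a classification of certain Moufang twin trees.

Glöckner and Willis [GW2] later proved that locally pro-$p$ contraction groups are nilpotent, which applies to locally pro-$p$ root groups. To my knowledge, the non-abelian case in positive characteristic, which includes the unitary groups over $\mathbb F_q(\!(s)\!)$, has remained open. We prove the full classification.

**Theorem A.** *For every system of root groups, $G^\dagger$ is closed in $\operatorname{Aut}(\mathcal T)$. It is topologically isomorphic to $\mathbf G(\mathbb K)$ modulo its centre, where $\mathbb K$ is a non-Archimedean local field and $\mathbf G$ is an absolutely simple, simply connected $\mathbb K$-group of $\mathbb K$-rank one. The tree $\mathcal T$ is its Bruhat–Tits tree, and the root groups are the unipotent radicals of the proper parabolic subgroups.*

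Write $\operatorname{con}(h)=\{g: h^ngh^{-n}\to1\}$ for the contraction group of $h$.

**Corollary B.** *Let $G\le\operatorname{Aut}(\mathcal T)$ be closed, non-compact and transitive on $\partial\mathcal T$. The following are equivalent.*

1. *Some hyperbolic element of $G$ has a closed contraction group.*
2. *The stabiliser of an end has a closed normal subgroup acting regularly on the other ends.*
3. *The smallest non-trivial closed normal subgroup of $G$ is a rank one algebraic group as in Theorem A.*

**Corollary C.** *Let $G$ be a unimodular locally compact group with no non-trivial compact normal subgroup. Suppose that, for some $h\in G$, the group $\operatorname{con}(h)$ is closed and non-trivial and $\overline{\langle h,\operatorname{con}(h)\rangle}$ is cocompact. Then $G$ is an almost connected rank one simple Lie group, or it has a cocompact closed normal subgroup as in Theorem A.*

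Theorem A also answers three questions left open in [CDM]: root groups are always full contraction groups, $G^\dagger$ is always closed, and the compact part of the Hua subgroup is always infinite. We make no claim about Moufang sets that do not come from locally finite trees.

**Method.** The task is to construct a field. We first show that the congruence quotients of a vertex stabiliser grow at most exponentially (§3), and deduce that root groups have non-trivial centre (§4). Linearising the action of small central root elements gives representations indexed by $\widehat{\mathbb Z}$, almost all locally compact (§5). The multiplicative ergodic theorem grades them by weights (§6). A Tits–Kantor–Koecher type computation then makes a central subgroup of the root group into a Jordan division algebra (§§7–8). This algebra supplies the field (§9). The two earlier classifications are not used.

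### Results quoted

**(Q1)** [BW, §3]. Let $\tau$ be an automorphism of a second countable totally disconnected locally compact group. The elements with relatively compact orbit form a closed subgroup $\operatorname{lev}(\tau)$. The *nub* $\overline{\operatorname{con}(\tau)}\cap\operatorname{lev}(\tau)$ is compact and is the same for $\tau^{-1}$. It is trivial if and only if $\operatorname{con}(\tau)$ is closed. In that case $\operatorname{con}(\tau^{-1})\operatorname{lev}(\tau)\operatorname{con}(\tau)$ is an identity neighbourhood, and $\operatorname{lev}(\tau)$ has a base of invariant compact open subgroups.

**(Q2)** [GW1, Theorems A and B]. A totally disconnected locally compact group with a contracting automorphism is the direct product of its closed torsion subgroup and finitely many $p$-adic unipotent groups. The torsion subgroup has a finite series whose factors are restricted powers of finite groups, so it is locally finite.

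**(Q3)** Oseledets' theorem over local fields ([Ra], [Ma, Ch. V, §2]). Let $A$ be a cocycle in $\mathrm{GL}_d(F)$, with $F$ a local field, over an invertible ergodic transformation of a standard probability space. Suppose $\log^+\|A^{\pm1}\|$ is integrable. Then there are a measurable equivariant splitting $F^d=\bigoplus V_i$ and constants $\chi_i$ such that, almost everywhere, $\frac1n\log\|A^{(n)}\xi\|\to\chi_i$ as $n\to\pm\infty$, uniformly for unit vectors $\xi\in V_i$.

**(Q4)** [Gr]. Let $J$ be a vector space and $x\mapsto Q_x\in\operatorname{End}(J)$ a quadratic map, with $Q_x$ invertible for $x\ne0$. Put $Q_{x,y}=Q_{x+y}-Q_x-Q_y$ and $D(x,w)y=Q_{x,y}w$. Suppose that $Q_e=1$ for some $e$, and that
$$D(x,w)Q_x=Q_xD(w,x),\qquad Q_{Q_xw}=Q_xQ_wQ_x .$$
Then $J$ is a quadratic Jordan division algebra; that is, the identities survive scalar extension.

**(Q5)** [MZ, §15]. A quadratic Jordan division algebra $J$ is of one of two kinds.

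* (a) $Q_xy=xyx$ in a division ring $\Delta$. Either $J=\Delta$, or $J$ is an additive group of symmetric elements for an involution $*$, with $1\in J$ and $dJd^*\subset J$ for all $d\in\Delta$.
* (b) $J$ is an Albert algebra over a field $\Omega$, or an outer ideal containing $1$ in the Jordan algebra of a quadratic form over a field $\Omega$.

**(Q6)** [CS, Corollary 1.4], which rests on work of Pink. Let $G$ be non-discrete, compactly generated, topologically simple, totally disconnected and locally compact. If $G$ has a faithful continuous finite-dimensional representation over a local field, then $G$ is $\mathbf G(\mathbb K)$ modulo its centre, with $\mathbf G$ absolutely simple, simply connected and isotropic over a local field $\mathbb K$. In particular $G$ is abstractly simple.

## 2. Notation

Fix a system of root groups and put $G=\overline{G^\dagger}$. Groups act on the left. Fix ends $\infty\ne o$ and put
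$$U=U_\infty,\qquad U^-=U_o,\qquad B=G_\infty,\qquad H=G_{\infty,o}.$$
The orbit map $U\to\partial\mathcal T\setminus\{\infty\}$ is a homeomorphism, and likewise for $U^-$. Hence $G^\dagger\cap B$ is dense in $B$, so $B$ normalises $U$. We use the following elementary facts from [CDM, §§2–3].

* $G$ is non-discrete, compactly generated and topologically simple, and it preserves the bipartition of $\mathcal T$.
* $B=U\rtimes H$ and $H=H_0\rtimes\langle t\rangle$. The compact group $H_0$ fixes the line $(\infty,o)$ pointwise, and $t$ translates it by two edges towards $o$. We have $U\subset\operatorname{con}(t)\subset UH_0$ and $U^-\subset\operatorname{con}(t^{-1})$.
* For $1\ne y\in U$ there is a unique $\mu_y\in U^-yU^-$ exchanging $o$ and $\infty$. It depends continuously on $y$. It reflects the line in the vertex where $yo$ branches off. The products $\mu_y\mu_{y'}$ generate $G^\dagger\cap H$.

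We define $\mu_y$ for $y\in U^-$ symmetrically. By uniqueness, $\mu_{y^{-1}}=\mu_y^{-1}$, and $\mu_{gyg^{-1}}=g\mu_yg^{-1}$ whenever $g$ preserves $\{o,\infty\}$.

Multiplication identifies $U^-\times H\times U$ with the dense open *big cell* $\{g:g\infty\ne o\}$. So the $\mu_y\mu_{y'}$ generate $H$ topologically.

Fix a vertex $x_0$ on the line and put $x_n=t^nx_0$. Let $K=G_{x_0}$, which is transitive on $\partial\mathcal T$, and fix $\mu\in K$ exchanging $o$ and $\infty$. Let $K_n$ be the pointwise stabiliser of the ball of radius $2n$ about $x_0$. Put
$$U_n=U\cap G_{x_n},\qquad U_n^-=U^-\cap G_{x_{-n}},\qquad q=[U_0:U_1].$$

If $Y\subset U^-$ is compact and $r\ge0$, then $t^{-n}Yt^n\subset K_r$ for large $n$. Therefore:

$$\text{for large } n,\ Y\text{ preserves each set } yU_{n+r}o\text{ with } y\in U_n.\tag{2.1}$$

The letter $C$ denotes constants that may change from line to line.

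## 3. Growth of congruence quotients

Let $\mathcal H$ be the horoball formed by the rays from the vertices of $Ux_0$ to $\infty$. It is the union, over $j\ge0$, of the balls of radius $2j$ about $x_{-j}$.

Call a closed subgroup $M_0\ne1$ of $G$ *horospherical* if it fixes $\mathcal H$ pointwise, is normalised by $UH_0$, and contains $tM_0t^{-1}$ with finite index. We write $M_n=t^nM_0t^{-n}$. Then $M_n\subset K_n$ for $n\geq0$.

**Lemma 3.1.** *A horospherical subgroup exists.*

*Proof.* Since $G$ is non-discrete, there is $g_r\in K_r\setminus K_{r+1}$ for arbitrarily large $r$. After conjugating in $K$, we may assume that $g_r$ moves $x_{r+1}$. A limit point of $t^{-r}g_rt^r\in K$ fixes $\mathcal H$ and moves $x_1$. So the pointwise stabiliser $M$ of $\mathcal H$ is non-trivial.

If $M\cap U\ne1$, let $M_0=M\cap U$. Otherwise $M$ centralises $U$, so it acts on $Uo\cong U$ by right translations; in that case let $M_0=M$. In both cases $M_0$ is $t$-equivariantly isomorphic to a closed subgroup $A\le U_0$ with $tAt^{-1}\subset A$.

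The indices $[A\cap U_n:A\cap U_{n+1}]$ are non-decreasing and at most $q$. Once they are constant, $t(A\cap U_n)t^{-1}=A\cap U_{n+1}$. So $tAt^{-1}$ has finite index in $A$. ∎

**Proposition 3.2.** *Let $M_0$ be horospherical, and let $\Gamma_n\le K_n$ be the closed normal subgroup of $K$ generated by $M_n$. For all $n\ge1$,*
$$[K:K_n]\le C^n\qquad\text{and}\qquad[U_0:U_0\cap\Gamma_n]\le C^n .$$

*Proof.* Suppose $d(x_0,gx_0)\le2j\le2n$. For $k\in K$ we have $gk\in Kt^iUH_0$ for some $|i|\le j$. Hence
$$g\Gamma_ng^{-1}\subset\Gamma_{n-j}.\tag{3.1}$$

*Step 1: $\Gamma_n$ has at most $Cq^{2n}$ orbits on $\partial\mathcal T$.* Give $\partial\mathcal T$ its $K$-invariant probability measure. Normalise Haar measure on the unimodular group $U$ so that $U_0$ has measure 1.

For $y\in U_{-j}$, with $j\ge0$, and for $l\ge1$, the vertex $yx_l$ is at distance at most $4j+2l$ from $x_0$. So $yU_lo$ has measure at least $\frac12q^{-2j-l}$. Thus on $U_{-j}o$ the boundary measure dominates $\frac12q^{-2j}$ times Haar measure.

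The group $M_0$ is non-trivial and normalised by $U$, so it moves $o$. Hence $\mu M_n\mu^{-1}\subset\Gamma_n$ moves $\infty$ to a point $yo$ with $y\in U_{-n-C}$. The orbit $\Gamma_n\infty$ is $U_0$-invariant, so it contains $U_0yo$. Its measure is therefore at least $q^{-2n}/C$. All orbits are $K$-translates of this one.

*Step 2: conjugacy classes.* Call $s\in G$ *tame* if its $K$-conjugacy class meets at most $C_s^{\,n}$ left cosets of $\Gamma_n$, for all $n\ge1$. By (3.1), products of tame elements are tame.

Let $s\in M_{-j}$ with $j\ge0$. By Step 1, $K$ is a union of at most $Cq^{2n+4j}$ sets $k_i\Gamma_{n+2j}(K\cap B)$. The group $K\cap B$ normalises $M_{-j}$. By (3.1), every $K$-conjugate of $s$ therefore lies in some $k_iM_{-j}k_i^{-1}\Gamma_n$. Since $[M_{-j}:M_n]=[M_0:M_1]^{n+j}$, the element $s$ is tame.

Because $G=KB$, the $K$-conjugates of $\bigcup_jM_{-j}$ generate a normal subgroup $G'$ of $G$. It consists of tame elements, and it is dense by topological simplicity.

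*Step 3: the first bound.* Choose a finite set $\Sigma\subset G'$ such that $\Sigma x_0$ is the sphere of radius 2. Suppose $g\in K$ and $gsg^{-1}\in sK_n$ for all $s\in\Sigma$. Then $g$ fixes every $s_1\cdots s_lx_0$ with $s_i\in\Sigma$ and $l\le n$, so $g\in K_n$. Thus $kK_n$ is determined by the cosets $ksk^{-1}K_n$, $s\in\Sigma$. Tameness gives the bound.

*Step 4: the second bound.* Being dense, $G'$ contains a translation of length 2. Being normal, it contains some $t'\in tH_0$. For $u\in U_0$, the convergent product $y=\prod_{i\ge0}t'^iut'^{-i}\in U_0$ satisfies $yt'y^{-1}=ut'$, as in Lang's theorem. So $U_0t'$ meets at most $C^n$ cosets of $\Gamma_{n+1}$. Now apply (3.1). ∎

After enlarging $C$, the first bound gives:

$$\text{for each } r\ge1 \text{ there are arbitrarily large } n \text{ with } [K_n:K_{n+r}]\le C^r.\tag{3.2}$$

## 4. Contraction groups and the centre of a root group

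**Proposition 4.1.** *We have $\operatorname{con}(t)=U$. Moreover $H_0$ has a base of open subgroups that are normal in $H$.*

*Proof.* By (Q1) applied to $H_0$, it suffices to show that $R=\operatorname{con}(t)\cap H_0$ is trivial.

*Step 1: $R$ is torsion-free.* Suppose $h\in R$ has prime order $\ell$. Then $h$ commutes with no element $g\in t^jH_0$ with $j>0$, because $g^nhg^{-n}\to1$. If $h$ centralises $y,y'\in U\setminus\{1\}$, then it commutes with $\mu_y\mu_{y'}$, so $yo$ and $y'o$ branch off at the same vertex. Hence $C_U(h)$ is discrete and compact, so it is finite.

Let $Y$ be the torsion subgroup of $U$. Using (Q2), we reach a contradiction in each of three cases.

* *$Y$ has elements of order $\ell$.* Every $U_n$ contains one. Its $\langle h\rangle$-conjugates generate a finite $h$-invariant subgroup of $U_n$ of order divisible by $\ell$. This subgroup has a non-trivial $h$-fixed element, so $C_U(h)$ is infinite.
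* *$Y\ne1$ has no element of order $\ell$.* Take $y\in Y\setminus U_0$. For large $n$, the element $t^nht^{-n}$ preserves the coset $y(Y\cap U_0)$. By coprime action it fixes a point of that coset. So $C_U(h)$ is unbounded.
* *$Y=1$.* Then $H$ acts faithfully and continuously on the $p$-adic Lie algebras of the factors of $U$. Conjugates of $h$ tend to $1$, so $h$ is unipotent. Having finite order, it is trivial.

*Step 2: an entropy count.* Put
$$H(r)=\{h\in H_0:t^jht^{-j}\in K_r\text{ for all }j\in\mathbb Z\},$$
and let $P_L(r)\le H_0$ be defined by the same conditions for $0\le j<L$ only. Since $K_{r+1}\subset K_r\cap t^{-1}K_rt$,
$$[H_0:P_L(r)]\le[K:K_r]\,[K_r:K_{r+1}]^{L}.\tag{4.1}$$

Suppose $R\ne1$. Each $H_0/H(r)$ has finite exponent, so Step 1 gives $R\cap H(r)\ne1$ for all $r$. By (3.2) we can choose $r_1<r_2<\cdots$ with $[K_{r_i}:K_{r_i+1}]\le C$, together with elements $h_i\in(R\cap H(r_i))\setminus H(r_{i+1})$.

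Replace $h_i$ by a $t$-conjugate, so that $t^jh_it^{-j}$ lies in $K_{r_{i+1}}$ for all $j>0$ but not for $j=0$. The elements $t^{-l}h_it^l$, for $0\le l<L$, then show that $[P_L(r_i):P_L(r_{i+1})]\ge2^L$. Apply (4.1) with $r=r_{m+1}$ and let $L\to\infty$. We get $2^m\le C$ for every $m$, which is absurd. ∎

**Proposition 4.2.** *The centre of $U$ is non-trivial.*

*Proof.* Let $M_0$ be horospherical. It lies in $\operatorname{con}(t)=U$. We show that it is central.

Fix $r\ge1$. Choose a $t$-invariant open subgroup $H'\le H_0$ acting trivially on the coset space $U_0/U_r$. It then acts trivially on every $U_n/U_{n+r}$. Choose $s$ with $K_s\subset U_0^-H'U_0$, and put
$$L_n=\{k\in K_s:[k,K_n]\subset K_{n+r}\}.$$
Let $n$ run through the values given by (3.2). Then the $L_n$ are normal subgroups of $K$ of bounded index.

Hence there is $j$, independent of $n$, such that $L_n$ contains some $y\in U_0\setminus U_j$. The orbit $L_no$ is $U_0^-$-invariant, so it contains the open set $U_0^-yo$. By compactness, only finitely many such open sets occur. Since $L_n$ acts by isometries of the visual ultrametric, $L_no\supset U_mo$ for some $m$ independent of $n$.

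Let $u\in U_m$ and $z\in M_n$. Choose $k\in L_n$ with $k^{-1}o=u^{-1}o$. Then $k=u^-hu$ with $u^-\in U_0^-$ and $h\in H'$. For large $n$, (2.1) gives
$$kzk^{-1}o\in uzu^{-1}U_{n+r}o .$$
On the other hand $kzk^{-1}\in zK_{n+r}$. So $z^{-1}uzu^{-1}\in U_{n+r}$.

Conjugating by $t^{-n}$ gives $[U_{m-n},M_0]\subset U_r$. Let $n\to\infty$, and then $r\to\infty$. ∎

By (Q2), the centre of $U$ contains a closed $H$-invariant subgroup $Z\ne1$ which is either isomorphic to $\mathbb Q_p^d$ or of prime exponent $p$. In the second case $Z$ is a locally compact vector space over $F=\mathbb F_p(\!(t)\!)$, hence finite-dimensional. Its closed $H$-invariant subgroups are subspaces, and **we choose $Z$ minimal** among the non-zero ones.

We write $Z$ additively. Let $\pi$ be the conjugation action of $H$ on $Z$, and abbreviate $\pi(t)z$ to $tz$. Put $Z_n=Z\cap U_n$ and $v(z)=\sup\{n:z\in Z_n\}$. Since $Z$ is central, $Z_0$ is horospherical. From now on $\Gamma_n$ refers to $M_0=Z_0$.

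## 5. A family of locally compact representations

For an additive map $a:Z\to Z$, put $v(a)=\inf_{z\ne0}(v(az)-v(z))$. Let $\mathcal A$ be the completion, for $v$, of the ring generated by $\pi(H)$.

By Proposition 4.1, $\pi:H\to\mathcal A$ is continuous. The same proposition shows that, for $\nu\in\widehat{\mathbb Z}$, the limit
$$\theta_\nu(a)=\lim_{n\to\nu}\pi(t)^{-n}a\,\pi(t)^n$$
exists. This defines a continuous isometric action of $\widehat{\mathbb Z}$ on $\mathcal A$, which fixes $\pi(t)$ and preserves $\pi(H_0)$.

Define $c:G\to\mathcal A$ by $c(u^-hu)=\pi(h)$ on the big cell, and $c=0$ elsewhere. Extend $c$ additively to the group ring. For $1\ne y\in U$,
$$c(y\mu)=\pi(\mu_y\mu)\in\pi(t^jH_0),\tag{5.1}$$
where $j$ is the signed distance from $x_0$ to the branch vertex of $yo$. This tends to $0$ as $y\to1$. Since the open sets $U^-B$ and $U\mu B$ cover $G$, the map $c$ is continuous.

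For $k\in K$, the number $v(c(k))$ equals the number of edges shared by the rays $[x_0,k\infty)$ and $[x_0,o)$. In particular $v(c(k))\ge0$, and $c(K)$ meets $\pi(t^jH_0)$ for every $j\ge0$.

The next lemma says that $c$ describes the first-order displacement of the boundary under small central root elements.

**Lemma 5.1.** *Fix $r$ and let $n$ be large. If $\gamma=\prod_ik_iz_ik_i^{-1}$ is any finite product with $k_i\in K$ and $z_i\in Z_n$, then*
$$\gamma o\in\Big(\sum_ic(k_i)z_i\Big)U_{n+r}\,o .$$

*Proof.* Consider one factor $kzk^{-1}$ and put $j=v(c(k))$.

If $j\ge r$, the horoball $kt^n\mathcal H$ contains $x_{n+r}$. So $kzk^{-1}o\in U_{n+r}o$, and also $c(k)z\in U_{n+r}$.

If $j<r$, then $k=u^-hu$ lies in a fixed compact subset of the big cell. We have $kzk^{-1}o=u^-(c(k)z)o$, and (2.1) applies.

Now let $y\in U_n$ and apply the one-factor case to $y^{-1}k$. By uniform continuity, $c(y^{-1}k)z\equiv c(k)z$ modulo $Z_{n+r}$. Thus $kzk^{-1}yo\in y\,(c(k)z)\,U_{n+r}o$. Since $Z$ is central, the lemma follows by induction on the number of factors. ∎

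For $\nu\in\widehat{\mathbb Z}$ and $z\in Z$, define $f_z:G\to Z$ by $f_z(g)=\theta_\nu(c(g))z$. Let $\rho$ denote right translation. All translates of the $f_z$ satisfy
$$f(u^-hg)=\theta_\nu(\pi(h))f(g),$$
so they are determined by their restrictions to $K$. Let $E_\nu\subset C(K,Z)$ be the closed subgroup they generate. Put
$$v(f)=\min_{k\in K}v(f(k)),\qquad E_\nu(n)=\{f\in E_\nu:v(f)\ge n\}.$$

The following properties are immediate.

* $G$ acts continuously on $E_\nu$. The group $K$ preserves $v$, and $\rho(t)^{\pm1}$ changes $v$ by at most 1.
* $f_z$ is fixed by $U$. We have $v(f_z)=v(z)$ and $\rho(h)f_z=f_{\theta_\nu(\pi(h))z}$. So $\rho$ is non-trivial, hence faithful.
* An element $x$ of the group ring acts as zero on $E_\nu$ if and only if $c(gxg')=0$ for all $g,g'\in G$.
* The *shift* $f\mapsto\pi(t)\circ f$ is a $G$-isomorphism $E_{\nu+1}\to E_\nu$ which raises $v$ by 1.

**Proposition 5.2.** *The function $\omega(\nu)=\log_p|E_\nu(0)/E_\nu(1)|$ is integrable for Haar measure on $\widehat{\mathbb Z}$. In particular almost every $E_\nu$ is locally compact.*

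*Proof.* Let $A_\nu(n)$ be the group generated by the $\rho(k)f_z$ with $k\in K$ and $z\in Z_n$. Let $\omega_i(\nu)$ be $\log_p$ of the size of the image of $A_\nu(-i)\cap E_\nu(0)$ in $E_\nu(0)/E_\nu(1)$. This depends only on $\theta_\nu\circ c|_K$ to finite precision, so it is locally constant in $\nu$. Also $\omega_i$ increases to $\omega$.

Take $\nu=0$, fix $r$, and let $n$ be large. To $f=\sum\rho(k_i)f_{z_i}\in A_0(n)$ associate $\gamma=\prod k_iz_ik_i^{-1}\in K_n$. Lemma 5.1, applied to all $K$-conjugates of $\gamma$, shows that $\gamma K_{n+r}$ determines $f$ modulo $E_0(n+r)$. Using the shift, we obtain
$$\sum_{i<r}\omega_i(n+i)=\log_p[A_0(n):A_0(n)\cap E_0(n+r)]\le\log_p[K_n:K_{n+r}].$$
Average over $n$ and use Proposition 3.2. This gives $\sum_{i<r}\int\omega_i\le Cr$ for every $r$. Monotone convergence gives $\int\omega\le C$. ∎

**Corollary 5.3.** *Suppose that $Z$ is a topological vector space over a local field and that $H$ acts linearly. Then $G$ has a faithful continuous finite-dimensional representation over that field.*

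*Proof.* Since $\theta_\nu(\pi(H))=\pi(H)$, each $E_\nu$ is a topological vector space under pointwise scalar multiplication, and $G$ acts linearly. A locally compact one is finite-dimensional. ∎

The corollary applies when $Z\cong\mathbb Q_p^d$. It also applies when $Z$ has exponent $p$ and $\pi(H_0)$ is finite, since then a power of $\pi(t)$ is central in $\pi(H)$.

**Until the end of Proposition 9.2, we assume that $Z$ has exponent $p$ and that $\pi(H_0)$ is infinite.** Our aim is to verify the hypothesis of Corollary 5.3.

**Lemma 5.4.** *Let $H'\le H_0$ be open and normal in $H$. There is $b\ge1$ such that $Z_{n+b}\subset\overline{[H',Z_n]}$ for all $n$.*

*Proof.* The group $\overline{[H',Z_0]}$ is a non-zero $H_0$-invariant $\mathbb F_p[[t]]$-module. By minimality it spans $Z$ over $F$, so it is open. Now conjugate by powers of $t$. ∎

## 6. Weights

We regard $E=E_\nu$ as a random space over $\widehat{\mathbb Z}$. The transformation $\nu\mapsto\nu+1$ is ergodic. When $t$ acts on $E$, it means $\rho(t)$.

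All the $E_\nu$ lie in the Polish group $C(K,Z)$ and are topologically generated by countably many continuous sections. The sets of pairs $(\nu,\xi)$ used below are Borel or analytic. So the standard projection and selection theorems give the required measurability.

An *operator* is a measurable family $T=(T_\nu)$ of continuous endomorphisms, defined almost everywhere and commuting with the shift. Each $\rho(g)$ is an operator.

For a sequence of operators, or of sets of operators, write
$$T_N=O[a]$$
if, for every $\epsilon>0$, the probability that $T_NE(0)\subset E((a-\epsilon)N)$ tends to 1 as $N\to\infty$. We allow $N$ to run through a subsequence.

By shift invariance, the same estimate holds starting from any deterministic level in place of $0$. Consequently
$$O[a]\cdot O[a']=O[a+a'].$$
A set that is $O[a]$ remains so when arbitrary finite sums of its members are added. A fixed operator is $O[0]$, and so is the image under $\rho$ of a compact subset of $G$.

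**Proposition 6.1.** *There is a decomposition $E=\bigoplus_{\lambda\in\Lambda}E^\lambda$, with $\Lambda\subset[-1,1]$ finite, whose projections $p_\lambda$ are operators commuting with $t$. It has the following properties.*

1. *If $j_N/N\to\kappa$, then $t^{j_N}p_\lambda=O[\kappa\lambda]$.*
2. *For $\lambda\ne0$, the space $E^\lambda$ is a finite-dimensional topological vector space over $\mathbb F_p(\!(t^{\operatorname{sign}\lambda})\!)$.*
3. *On $E^0$, we have $t^N\to1$ uniformly on compact sets as $N\to0$ in $\widehat{\mathbb Z}$.*

*Proof.* A measurable function $m:\widehat{\mathbb Z}\to\mathbb Z\cup\{\pm\infty\}$ with $m(\nu+1)=m(\nu)-1$ is infinite almost everywhere. Apply this to the minimum of $v$ on the compact nub of $t$. It follows that the nub is almost surely zero.

By (Q1), the subgroups $E^\pm=\operatorname{con}(t^{\pm1})$ and $E^0=\operatorname{lev}(t)$ are closed, and their sum is direct and open. Apply the same observation to the least $n$ such that $E(n)$ lies in this sum. We get $E=E^-\oplus E^0\oplus E^+$. The projections are continuous by the open mapping theorem. Statement (3) follows from (Q1).

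The group $E^+$ is a locally compact $F$-vector space, hence finite-dimensional. Put
$$L(n)=\{\xi\in E^+:t^j\xi\in E(n)\text{ for all }j\ge0\}.$$
This is an $\mathbb F_p[[t]]$-lattice in $E^+$. Let $d(\nu)$ and $l(\nu)$ be the $\mathbb F_p$-dimensions of $(E^+\cap E(0))/L(0)$ and $L(0)/L(1)$. Then
$$\sum_{i<n}l(\nu+i)\le\sum_{i<n}\omega(\nu+i)+d(\nu+n).$$
By recurrence, $d(\nu+n)$ is almost surely bounded along a subsequence. Birkhoff's theorem therefore gives $\int l\le\int\omega<\infty$.

Choose a measurable basis of $L(0)$. Since $t^{l}L(0)\subset L(1)\subset L(0)$, the inverse shifts form an integrable cocycle in $\mathrm{GL}(E^+)$. By (Q3), $E^+=\bigoplus V_i$, where $V_i\cap L(n)$ lies between two lattices of the form
$$t^{\chi_in+o(|n|)}(V_i\cap L(0))\qquad(n\to\pm\infty).$$
Since $L(n)\subset tL(n-1)$, each $\chi_i\ge1$. Put $E^{1/\chi_i}=V_i$. Statement (1) holds for it, because $L(n)\subset E(n)$ and the projection of $E(0)$ is compact.

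Treat $E^-$ in the same way, using $t^{-1}$. ∎

The *component of degree $\beta$* of an operator $T$ is $T_\beta=\sum_\lambda p_{\lambda+\beta}Tp_\lambda$. We shall use two rules repeatedly.

**(R1)** If $T_N=O[a]$ is homogeneous of degree $\beta$ and $j_N/N\to\kappa$, then $t^{j_N}T_Nt^{-j_N}=O[a+\kappa\beta]$.

**(R2)** Suppose the $T_N$ belong to a family of non-zero operators that depends pointwise continuously on a parameter in a compact metric space. Then $T_N$ is not $O[a]$ for any $a>0$.

Rule (R1) follows from Proposition 6.1(1). For (R2), suppose otherwise. Pass to a subsequence along which the parameters converge and $T_NE(0)\to0$ almost surely. The limit operator kills $E(0)$. By shift invariance it is zero, a contradiction.

**Proposition 6.2.** *The group $H$ preserves each $E^\lambda$, and $\rho(\mu)E^\lambda=E^{-\lambda}$. For $u\in U$, the operator $\rho(u)-1$ has components of positive degree only.*

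*Proof.* If $t^NTt^{-N}=O[0]$, then $T_\beta=O[-\beta]$ by (R1). So $T_\beta=0$ for $\beta<0$, by (R2). This applies to $\rho(U)$. It also applies to $\rho(H)$, in both time directions.

The elements $t^j\mu t^j$ lie in a compact set. So $p_{\lambda'}\rho(\mu)p_\lambda=O[|\lambda+\lambda'|]$, and this operator vanishes unless $\lambda'=-\lambda$.

It remains to show that the homomorphism $u\mapsto\rho(u)_0$ is trivial. We first claim that
$$\rho(\Gamma_N)-1=O[\epsilon]\quad\text{for some }\epsilon>0.\tag{6.1}$$
Choose $H'$ as in Lemma 5.4, acting trivially on $Z_0/Z_1$. Then $\pi(H')$ is pro-$p$, so it is the image of a Sylow pro-$p$ subgroup $H_p$ of $H'$. By Lemma 5.4, $Z_{bj}$ lies in the $(j+1)$-st term of the closed lower central series of the pro-$p$ group $H_pZ_0$. Hence $Z_{bj}$, and with it $\Gamma_{bj}$, acts trivially on every continuous $\mathbb F_p[K]$-module of dimension at most $j$. By Birkhoff's theorem, $\dim E(0)/E(\epsilon N)$ is asymptotic to $\epsilon N\int\omega$. This proves (6.1).

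Let $U'$ be the kernel of $u\mapsto\rho(u)_0$. It is closed, normal and $t$-invariant. Suppose $U'\ne U$. Then $[U_0U':U_jU']\ge2^j$.

By the second bound in Proposition 3.2, there is $u_N\in U_0\cap\Gamma_N$ lying in $U_jU'\setminus U_{j+1}U'$ for some $0\le j=j_N\le CN$. By (6.1) and (R1), along a subsequence,
$$t^{-j}(\rho(u_N)_0-1)t^{j}=O[\epsilon].$$
These operators belong to the compact family $\{\rho(u)_0-1:u\in U_0\setminus U_1U'\}$, whose members are non-zero. This contradicts (R2). ∎

We record three consequences.

**(W1)** The augmentation ideal $\mathfrak u$ of $\mathbb F_p[U]$ acts nilpotently on $E$. Let $d$ be minimal with $\rho(\mathfrak u^d)=0$.

**(W2)** $E^1=\{f_z:z\in Z\}$, and $p_1\rho(g)f_z=f_{\theta_\nu(c(g))z}$.

Indeed, $p_\lambda f_z=t^{-N}p_\lambda f_{t^Nz}$ vanishes for $\lambda<1$, by Proposition 6.1(1). The $U^-$-translates of the $f_z$ span a dense subgroup of $E$, and $U^--1$ lowers weights. Both statements follow.

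**(W3)** $K$ is virtually pro-$p$.

Indeed, $U$ has $p$-power exponent by (W1), so $q$ is a power of $p$. Let $H'\le H_0$ be open, $t$-invariant and trivial on $U_0/U_1$. By coprime action, a $p'$-element of $H'$ has a fixed point in every coset $yU_{n+1}$ with $y\in U_n$. Its fixed points are then dense in $U$, so it is trivial. Thus $H'$ is pro-$p$. Finally, the pointwise stabilisers of the segments $[x_{-n},x_n]$, for $n\ge1$, have successive indices $q^2$ and intersection $H_0$.

## 7. The degree of a central root element

Let $\alpha>0$ be the least degree of a non-zero component of $\rho(z)-1$, for $z\in Z$. Thus $\alpha\le2$. Put
$$\hat z=\rho(z)_\alpha .$$
The map $z\mapsto\hat z$ is additive and $H$-equivariant. By minimality of $Z$, it is injective.

Put $Z^-=\mu Z\mu^{-1}$ and $Z^-_n=Z^-\cap U^-_n$. For $w\in Z^-$ put $\hat w=\rho(w)_{-\alpha}$.

By (R1), there is $\alpha'>\alpha$ such that, uniformly for $z\in Z_N$,
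$$\hat z=O[\alpha],\qquad\rho(z)=1+\hat z+O[\alpha'].\tag{7.1}$$
By (R1) and (R2),
$$\text{if } v(z_N)\ge0,\ \limsup v(z_N)/N\le\kappa\ \text{ and }\ \hat z_N=O[a],\ \text{ then } a\le\alpha\kappa.\tag{7.2}$$

**Lemma 7.1.** *Uniformly for $z\in Z_N$ and for $g$ in a compact subset of $G$,*
$$\big(\rho(g)\hat z\rho(g)^{-1}\big)_\alpha=\widehat{c(g)z}+O[\alpha'].$$

*Proof.* If $g=u^-hu$, then $gzg^{-1}=u^-(c(g)z)(u^-)^{-1}$. Apply $\rho$ and (7.1), and take components of degree $\alpha$. Conjugation by $u^-$ only adds terms of lower degree. This proves the lemma on compact subsets of the big cell.

It remains to treat $g=y\mu b$, with $y\in U$ and $b\in B$ in compact sets. Choose $u_1,\dots,u_{2d}\in U$ growing so fast that no non-empty ordered subproduct lies in a fixed compact subgroup containing all these $y$.

By (W1), the element $x=\prod(u_i-1)$ acts as zero on operators by conjugation, and $c(xg)=0$. So both main terms in the lemma, evaluated at $g$, equal the same signed sum of their values at points of a compact subset of the big cell. ∎

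**Lemma 7.2.** *Some $\hat z$ is non-zero on $E^{-1}$. Symmetrically, some $\hat w$ is non-zero on $E^1$.*

*Proof.* Suppose not. Then $(\rho(Z_N)-1)p_{-1}=O[\alpha']$. Since $Z$ commutes with $U$, (7.1) gives $\hat Z_N\,p_\lambda\rho(u)p_{-1}=O[\alpha']$ for each $u\in U$ and each $\lambda$.

The $U$-translates of $E^{-1}$ span a dense subgroup of $E$. So there is a countable family of measurable sections $\eta$, spanning a dense subgroup of $E^\lambda$, such that
$$v(\hat Z_N\eta)\ge(\alpha'-o(1))N\quad\text{in probability}.$$

Let $\lambda=0$. Then $\hat z\,t^{-N}\eta=t^{-N}\widehat{t^Nz}\,\eta$ has valuation at least $(\alpha'-\alpha-o(1))N$ in probability. Take $N=n!$. By Proposition 6.1(3), $\hat z\eta=0$.

Let $\lambda\ne0$. Put $\tau=t^{\operatorname{sign}\lambda}$ and take a small $\epsilon>0$. We have two estimates, both in probability.

* For $0\le i\le\epsilon N$, the sets $\hat Z_N\tau^i\eta\subset\tau^i\hat Z_{\lfloor(1-\epsilon)N\rfloor}\eta$ have valuation at least $((1-\epsilon)\alpha'-\epsilon-o(1))N$.
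* The set $\hat Z_N\tau^{\lceil\epsilon N\rceil}\mathbb F_p[[\tau]]\eta$ has valuation at least $(\alpha+|\lambda|\epsilon-o(1))N$.

With probability arbitrarily close to 1, a fixed finite set of the $\eta$ generates an $\mathbb F_p[[\tau]]$-lattice containing $p_\lambda E(n_0)$, for a fixed $n_0$. Hence $\hat Z_Np_\lambda=O[a]$ for some $a>\alpha$. By (R1) and (R2), $\hat zp_\lambda=0$.

Thus every $\hat z$ is zero, a contradiction. ∎

**Proposition 7.3.** $\alpha\ge1$.

*Proof.* Fix $0<\epsilon<\alpha/2$. For a large integer $m$, let $I$ be the two-sided ideal of $\mathbb F_p[K]$ generated by $Z_m-1$. We estimate the action of $I^r$ from both sides and compare the estimates using Lemma 7.1.

**Claim 1.** *If $m$ is large, then $\rho(I^{\lfloor\sigma N\rfloor})=O[(\alpha-2\epsilon)m\sigma]$ for every $\sigma\ge0$.*

Let $\mathcal B$ be the set of $\nu$ for which
$$\rho(I)E_\nu(n)\not\subset E_\nu(n+(\alpha-\epsilon)m)\quad\text{for some }n\in[-2m,0].$$
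Apply (7.1) on a grid of mesh $\epsilon m/2$. This shows that the measure of $\mathcal B$ tends to 0 as $m\to\infty$. Hence $\int_{\mathcal B}\omega\to0$.

By (W3), $K$ has an open normal pro-$p$ subgroup $P$. Refine the chain $(E(n))$ to a chain of $K$-modules with simple quotients. The group $P$ acts trivially on each quotient. By Lemma 5.4, $Z_m$ lies at depth at least $m/b'$ in the closed lower central series of $P$, where $b'$ is independent of $m$. So $I$ moves each term of the chain down by at least $m/b'$ steps.

Start at $E(0)$ and apply $I$ repeatedly. By the definition of $\mathcal B$, each application does one of two things:

* it advances the level by at least $(\alpha-\epsilon)m$; or
* it passes at least $m/b'$ simple quotients, all lying at levels $n$ with $\nu+n\in\mathcal B$.

The number of applications needed to reach $E(L)$ is therefore at most
$$1+\frac{L}{(\alpha-\epsilon)m}+\frac{b'}m\sum_{0\le n<L}(\omega1_{\mathcal B})(\nu+n).$$
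Birkhoff's theorem now proves Claim 1.

**Claim 2.** *If $m$ is large, there is $C_m$ with the following property. For all $z\ne0$ and $r\ge1$, some $x\in I^r$ satisfies*
$$v(c(x)z)\le v(z)+(\alpha+2\epsilon)mr+C_m .$$

We first construct elements that make $c$ multiplicative. Put $\mathfrak S=(\mathfrak u^{d-1}\cap\mathbb F_p[U_0])\,\mu$. For $s\in\mathfrak S$, we have $\rho(usu^-)=\rho(s)$ for all $u\in U$ and $u^-\in U^-$. Hence
$$c(gsg')=c(g)\,c(s)\,c(g').\tag{7.3}$$
This holds for $g,g'$ in the big cell, and then everywhere by continuity. Conjugating by powers of $t$ shows that $\rho(\mathfrak S)\ne0$, so $c(\mathfrak S)\ne0$.

For any $\nu$, the common kernel of $\theta_\nu(c(\mathfrak S))$ is closed and stable under $\pi(H_0)$ and $\pi(t)$. This follows from the identity
$$c(hxh^{-1}\mu)=\pi(h)\,c(x\mu)\,\pi(\mu^{-1}h^{-1}\mu).$$
By minimality, the kernel is zero or open. If it were open, $\theta_{\nu+j}(c(\mathfrak S))$ would kill $Z_0$ for all large $j$. By density every twist would kill $Z_0$, forcing $c(\mathfrak S)=0$. So the kernel is zero.

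By compactness of $\widehat{\mathbb Z}\times(Z_0\setminus Z_1)$, there is $C_0$, independent of $m$, such that
$$\text{for every }z\ne0\text{ there is }s\in\mathfrak S\text{ with }v(z)\le v(c(s)z)\le v(z)+C_0.\tag{7.4}$$

Call an integer $l$ *good* if, for every $z$ with $l\le v(z)\le l+C_0$, some $x\in I$ satisfies $v(c(x)z)\le v(z)+(\alpha+\epsilon)m$. This is a locally constant condition on $l\in\widehat{\mathbb Z}$, so the good integers form a periodic set. We show that its density tends to 1 as $m\to\infty$.

By Lemma 7.2, ergodicity and minimality, the operators $\hat w$, for $w\in Z^-$, almost surely have zero common kernel on $E^1$. By compactness, the following event has probability as close to 1 as we wish, if $j$ is large: every $\xi\in E^1$ with $v(\xi)=0$ satisfies $v(\hat w\xi)\le j$ for some $w\in Z^-_{-j}$.

Use this at level $m+j$ and conjugate by $t^{m+j}$. With the same probability, every such $\xi$ satisfies $v(t^{m+j}\hat w\xi)\le m+2j$ for some $w\in Z_m^-$. Now $\hat w\xi=p_{1-\alpha}(\rho(w)-1)\xi$. So Proposition 6.1(1) gives
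$$v\big((\rho(w)-1)\xi\big)\le(\alpha+\epsilon)m,$$
outside a further event whose probability tends to 0 with $m$. Since $v(\rho(x)f_z)=\min_{k\in K}v(\theta_\nu(c(kx))z)$, the density statement follows.

Starting from $z$, perform the following four operations $r$ times.

1. Apply some $c(s)$ as in (7.4).
2. Apply an element of $c(K)$ that raises the valuation exactly to the next good integer.
3. Apply some $c(s')$ as in (7.4).
4. Apply an element of $c(I)$ that raises the valuation by at most $(\alpha+\epsilon)m$.

By (7.3), the composite is $c(x)$ for some $x\in I^r$. Valuations never decrease, so operation 2 skips each bad integer at most once. The total increase $L$ therefore satisfies
$$L\le r\big((\alpha+\epsilon)m+2C_0\big)+\delta L+\Pi,$$
where $\delta$ and $\Pi$ are the density and the period of the bad integers. Since $\delta\to0$ as $m\to\infty$, Claim 2 follows.

**Conclusion.** Fix $m$ satisfying both claims. Choose $\sigma>0$ with $\alpha+\alpha m\sigma<\alpha'$. For each $N$, take $z$ with $v(z)=N$, put $r=\lfloor\sigma N\rfloor$, and take $x\in I^r$ from Claim 2.

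For $g\in K$ and any operator $T$,
$$gTg^{-1}-T=(g-1)Tg^{-1}+T(g^{-1}-1).$$
So the conjugation action of $x$ sends $\hat z$ into $\sum_{i+j=r}\rho(I^i)\,\hat z\,\rho(I^j)$. By Claim 1, applied on a fine grid of values of $i/N$, this set is $O[\alpha+(\alpha-2\epsilon)m\sigma]$. By Lemma 7.1, the same estimate holds for $\widehat{c(x)z}$.

Claim 2 and (7.2) now give
$$\alpha+(\alpha-2\epsilon)m\sigma\le\alpha\big(1+(\alpha+2\epsilon)m\sigma\big).$$
Thus $\alpha-2\epsilon\le\alpha(\alpha+2\epsilon)$. Letting $\epsilon\to0$ gives $\alpha\ge1$. ∎

## 8. A Jordan division algebra

For $z\in Z$ and $w\in Z^-$, put $Q_zw=\mu_zw\mu_z^{-1}\in Z$, with $Q_0=0$. Define $Q_w:Z\to Z^-$ symmetrically, and use the notation $Q_{z,y}$ and $D(z,w)$ of (Q4). Every statement below also holds with $Z$ and $Z^-$ exchanged.

Equivariance of the maps $\mu_z$ gives
$$Q_{Q_zw}=Q_zQ_wQ_{-z}.\tag{8.1}$$

Put $P_z=\rho(z)_2$. By (W2) and (5.1), the map $P_z:E^{-1}\to E^1$ is the twist of $Q_z$ by $\theta_\nu$, once $Z^-$ is identified with $Z$ through $\mu$. Proposition 7.3 gives
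$$P_{z+y}=P_z+P_y+\rho(z)_1\rho(y)_1.\tag{8.2}$$
Hence $Q_{z,y}$ is biadditive, and it vanishes if $\alpha>1$.

**Lemma 8.1.** *Suppose $\alpha=1$. On $X=E^{-1}\oplus E^0\oplus E^1$ we have*
$$\widehat{Q_zw}=P_z\hat w-\hat z\hat w\hat z+\hat wP_{-z}.\tag{8.3}$$

*Proof.* Let $N$ run through the factorials, so that $N\to0$ in $\widehat{\mathbb Z}$. Put $w_N=t^{-N}wt^N$. By Proposition 4.1, $Q_zw_N=t^Ny_N$ with $y_N\to Q_zw$. Lemma 7.1, with $g=z\mu$, gives
$$\widehat{t^Ny_N}=P_z\hat w_N-\hat z\hat w_N\hat z+\hat w_NP_{-z}+O[\alpha'],\qquad\alpha'>1.\tag{8.4}$$

We rescale this identity. Consider measurable sections of $X$, with convergence in probability. The shift defines an invertible map
$$(S\xi)(\nu)=\pi(t)\circ\xi(\nu+1).$$
It commutes with all operators and raises the distribution of $v$ by 1. Define $\tau_N=t^NS^{-N\lambda}$ on sections of $E^\lambda$, for $\lambda=-1,0,1$.

If $\xi_N\to\xi$, then $\tau_N^{\pm1}\xi_N\to\xi$. On $E^0$ this is Proposition 6.1(3). On $E^1$, the map $\tau_N$ sends the section $f_{z(\nu)}$ to $f_{z(\nu-N)}$, and translation on $\widehat{\mathbb Z}$ is continuous in probability. On $E^{-1}$ it is likewise a translation, composed with an element of $H_0$ that tends to 1.

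Finally,
$$S^{-N}\hat w_N=\tau_N^{-1}\hat w\,\tau_N,\qquad S^{-N}\widehat{t^Ny_N}=\tau_N\,\hat y_N\,\tau_N^{-1}.$$
Multiply (8.4) by $S^{-N}$, apply it to a section, and pass to the limit. The error term tends to zero because $\alpha'>1$. ∎

In the rest of this section, operators are restricted to $X$. When $\alpha=1$, the map $z\mapsto\hat z|_X$ is injective, by Lemma 7.2 and minimality.

**Lemma 8.2.** *For $y,z\in Z$ and $w\in Z^-$,*
$$D(z,w)Q_y+Q_yD(w,z)=Q_{y,D(z,w)y}.\tag{8.5}$$

*Proof.* If $\alpha>1$, all terms vanish. Let $\alpha=1$. The operators $\hat z$, for $z\in Z$, commute. Polarising (8.3) gives
$$[\hat z,[\hat y,\hat w]]=\widehat{D(z,w)y}.$$
Put $A=[\hat z,\hat w]$ and $y'=D(z,w)y$. Then
$$[A,\hat y]=-\hat y',\qquad[A,\hat w']=\widehat{D(w,z)w'}.$$

By (8.2) and (8.3), $[P_y,\hat w]=\widehat{Q_yw}+[\hat y,\hat w]\hat y$. Also $\hat zP_y=P_y\hat z=0$, for degree reasons. Hence $[A,P_{\pm y}]=-\hat y'\hat y$.

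Now apply $[A,\cdot\,]$ to (8.3) for the pair $(y,w')$. The result is (8.5), evaluated at $w'$. ∎

**Lemma 8.3.** $Q_{-z}=Q_z$.

*Proof.* We may assume that $p$ is odd. Then $Q_z=\frac12Q_{z,z}+\ell_z$, where $\ell_z$ is additive in $z$. In (8.1), take the part that is odd in $w$, and then the part that is odd in $z$. This gives
$$2\ell_{\ell_zw}=\ell_z\ell_wQ_{z,z}-Q_{z,z}\ell_w\ell_z.\tag{8.6}$$
We claim that the right side is zero. This is clear if $\alpha>1$.

Let $\alpha=1$ and put $L_z=\frac12(P_z-P_{-z})$. By (8.3), $[L_z,\hat w]=\widehat{\ell_zw}$, and $L_z$ commutes with $\hat Z$. So $L_z$ commutes with every $[\hat y,\hat w']$. By symmetry, so does $L_w$. Hence $\ell_z\ell_w$ commutes with every $D(y,w')$.

Apply $[L_z,\cdot\,]$ to $[\hat w',\hat w'']=0$, and argue symmetrically with $L_w$. We get
$$D(\ell_zw',w'')=D(\ell_zw'',w'),\qquad D(y,\ell_wy')=D(y',\ell_wy).$$
Therefore
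$$\ell_z\ell_wD(z,w')z=D(\ell_z\ell_wz,w')z=D(\ell_zw',\ell_wz)z=D(z,\ell_w\ell_zw')z .$$
This proves the claim.

Thus $\ell_{\ell_zw}=0$. By minimality, the map $z\mapsto\ell_z$ is zero or injective. If it were injective, we would get $\ell_zw=0$ for all $z$ and $w$, a contradiction. So it is zero. ∎

Fix $0\ne e\in Z$. By Lemma 8.3, $\mu_e^2$ centralises $Z$ and $Z^-$. Identify $Z^-$ with $Z$ through $\mu_e$. The two families $Q$ then coincide, $Q_e=1$, and
$$Q_z=c(z\mu_e),\qquad\text{which equals }\pi(\mu_z\mu_e)\text{ for }z\ne0.$$

**Proposition 8.4.** *$(Z,Q,e)$ is a quadratic Jordan division algebra over $\mathbb F_p$.*

*Proof.* We use (Q4). The map $Q$ is quadratic, and (8.1) gives the last identity there. It remains to show $D(z,w)Q_z=Q_zD(w,z)$. This statement does not depend on the identification, and $e$ is arbitrary. So it suffices to prove $D(e,w)=D(w,e)$.

Put $V_w=Q_{e,w}$. Taking $z=y=e$ in (8.5) gives
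$$D(e,w)+D(w,e)=2V_w.\tag{8.7}$$
This settles $p=2$.

Let $p$ be odd. Then $D(e,e)=2$, so $V_ye=2y$. Add (8.5) for the pairs $(e,w)$ and $(w,e)$. This gives $V_wQ_y+Q_yV_w=Q_{y,V_wy}$. Polarising at $e$ gives
$$V_wV_y+V_yV_w=V_{V_wy}+2Q_{y,w}.$$
So $V_{V_wy}$ is symmetric in $w$ and $y$. Evaluating at $e$ gives $V_wy=V_yw=D(e,w)y$. By (8.7), $D(e,w)=V_w=D(w,e)$. ∎

## 9. The field

Write $J=(Z,Q,e)$. For $z\ne0$, the operator $Q_z$ raises all valuations by the same integer $v(Q_z)$. This integer is zero exactly when $zo$ and $eo$ branch off at the same vertex.

**Lemma 9.1.** *There is $z\ne0$ such that $v(Q_z)>0$ and $Q_z$ commutes with every $Q_y$.*

*Proof.* It suffices to find an infinite additive subgroup of $J$ all of whose elements $z$ have central $Q_z$. The non-zero elements of an infinite subgroup cannot all branch off at one vertex. So one of them has $v(Q_z)\ne0$, and we replace it by its Jordan inverse if necessary.

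Fix $a\in J$ with $v(Q_a)>0$ and apply (Q5).

In case (b), $Q_a$ is algebraic over $\Omega$ but not over $\mathbb F_p$. So $\Omega$ is infinite. The additive span of $\{\omega^2e:\omega\in\Omega\}$ is the required subgroup.

In case (a), it suffices to show that $\Delta$ has infinite centre. We can then use the span of the squares of the central elements, taking only symmetric ones if there is an involution.

Since $a^n\to0$ in $J$, substitution defines a continuous additive map $\mathbb F_p(\!(a)\!)\to J$. By continuity of $Q$, it is a unital Jordan homomorphism. By Hua's theorem on Jordan homomorphisms of division rings, it is a ring homomorphism into $\Delta$. Let $L$ be its image. Put $\delta(x)=ax-xa$.

*The left $L$-span of $\delta(J)$ is finite-dimensional.* Suppose $\delta(x_1),\dots,\delta(x_n)$ are linearly independent, with $x_i\in J$. Define a continuous additive map
$$\psi:L^n\to J^2,\qquad\psi(f)=\Big(\sum Q_{f_i,1}x_i,\ \sum Q_{f_i,a}x_i\Big).$$
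It is injective, because $\sum f_i\delta(x_i)=a\psi_1(f)-\psi_2(f)$. Moreover $\psi(af)=\Psi\psi(f)$, where
$$\Psi(y_1,y_2)=(Q_{a,1}y_1-y_2,\ Q_ay_1).$$
The map $\Psi$ is a linear automorphism of the finite-dimensional $\mathbb F_p(\!(Q_a)\!)$-space $J^2$. Its contracting subspace is locally compact, hence finite-dimensional over $\mathbb F_p(\!(\Psi)\!)$. The map $\psi$ embeds $L^n$ linearly in that subspace. So $n$ is bounded.

We have $\delta(\Delta)\subset J+aJ$. This is trivial if $J=\Delta$. Otherwise $J$ contains all traces $x+x^*$, and
$$\delta(x)=a(x+x^*)-(xa+(xa)^*).$$
It follows that $\delta^2(\Delta)$ is finite-dimensional over $L$.

If $\delta^2=0$, then the transcendental element $a^p$ is central, and we are done.

Otherwise $\delta^2(\Delta)$ is a non-zero left vector space over the division ring $\Delta'=\ker\delta$, which contains $L$. So $\Delta'$ is finite-dimensional over $L$. Since $\ker\delta^2$ has dimension at most 2 over $\Delta'$, the ring $\Delta$ is also finite-dimensional over $L$. Thus $\Delta^{\mathrm{op}}$ embeds in a matrix ring over $L$ and satisfies a polynomial identity. By Kaplansky's theorem, $\Delta$ is finite-dimensional over its centre. As $\Delta$ is infinite, so is its centre. ∎

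Take $z$ as in the lemma. Put $t'=\mu_z\mu_e$ and $\gamma=\pi(t')=Q_z$. Then $Z$ is a finite-dimensional topological vector space over the local field $\mathbb F_p(\!(\gamma)\!)$.

**Proposition 9.2.** *The group $H$ acts $\mathbb F_p(\!(\gamma)\!)$-linearly on $Z$.*

*Proof.* Let $\mathcal M\subset\mathcal A$ be the closed ring generated by the $Q_y$. Equivalently, it is generated by all $\pi(\mu_y\mu_{y'})$ with $y,y'\in Z\setminus\{0\}$. So it is normalised by $\pi(H)$.

The ring $\mathcal M$ is a finite-dimensional $\mathbb F_p(\!(\gamma)\!)$-algebra. Its radical is nilpotent and normalised by $\pi(H)$, so it is zero by minimality of $Z$. Hence the centre $\mathcal C$ of $\mathcal M$ is a finite product of fields.

Put $\Phi(y)=c(y\mu_e)$ for $y\in U$. The $\Phi(y)$ with $y\ne1$ generate $\pi(H)$ topologically. So it suffices to show that they centralise $\mathcal C$.

Fix a primitive idempotent $\varepsilon\in\mathcal C$. For $y\ne1$, define a homomorphism
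$$\sigma_y:\mathcal C\to\varepsilon\mathcal C,\qquad\sigma_y(\lambda)=\varepsilon\,\Phi(y)^{-1}\lambda\,\Phi(y).$$
Then $\lambda\,\Phi(y)\varepsilon=\Phi(y)\varepsilon\,\sigma_y(\lambda)$. So $\Phi(y)\varepsilon$ is a non-zero joint eigenvector, with character $\sigma_y$, for the left action of $\mathcal C$ on the right $\varepsilon\mathcal C$-vector space $\mathcal A\varepsilon$. Eigenvectors with distinct characters are linearly independent.

For $y\in Z$, the character $\sigma_y$ is the projection $\lambda\mapsto\varepsilon\lambda$. Suppose that some $\sigma_y$ differs from this projection, and put $Y=\{y':\sigma_{y'}=\sigma_y\}$. This set is closed in $U\setminus\{1\}$ and disjoint from $Z$. It is invariant under conjugation by $t'$, because $\Phi(t'y't'^{-1})=\gamma\Phi(y')\gamma$.

Therefore $Y\cap yZ$ is bounded. Otherwise, conjugating an unbounded sequence by suitable powers of $t'$ would produce a limit point in $Y\cap Z$.

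Choose $z_1,\dots,z_d\in Z$ so that $yz_W\notin Y$ for every non-empty $W\subset\{1,\dots,d\}$, where $z_W=\sum_{i\in W}z_i$. By (W1),
$$\sum_W(-1)^{|W|}\,\Phi(yz_W)\,\varepsilon=0 .$$
Only the term $W=\varnothing$ has character $\sigma_y$. This contradicts linear independence.

So every $\sigma_y$ is the projection. Since $\varepsilon$ was arbitrary, every $\Phi(y)$ centralises $\mathcal C$. ∎

**Proof of Theorem A.** In every case, Corollary 5.3 now applies. By (Q6), $G$ is $\mathbf G(\mathbb K)$ modulo its centre, and $G$ is abstractly simple. Its non-trivial normal subgroup $G^\dagger$ therefore equals $G$.

The group $G$ acts properly and cocompactly on both $\mathcal T$ and its Bruhat–Tits building. So these spaces are quasi-isometric, and the $\mathbb K$-rank is one.

Both trees can be recovered from $G$. The vertices are the maximal compact subgroups. Two of them are adjacent exactly when their intersection lies in no third. Hence the trees are equivariantly isomorphic.

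By Proposition 4.1, the root groups are the contraction groups of hyperbolic elements. These are the unipotent radicals of the proper parabolic subgroups. ∎

**Proof of Corollary B.** The implication (1)⇒(2) is [CDM, Theorem C].

Under (2), the conjugates of the normal subgroup form a system of root groups. By [CDM, Proposition 3.5], $\overline{G^\dagger}$ is the smallest non-trivial closed normal subgroup of $G$. So Theorem A gives (3).

Under (3), take a hyperbolic element $h$ of the algebraic normal subgroup. Its contraction group in $G$ lies in that subgroup, because $h$ is trivial in the quotient. So it is a unipotent radical, and hence closed. ∎

**Proof of Corollary C.** By [CCMT, Theorem 8.1], either $G$ is an almost connected rank one simple Lie group, or it acts continuously, properly and faithfully on a locally finite tree, 2-transitively on the ends.

In the second case, $\operatorname{con}(h)\ne1$ forces $h$ to be hyperbolic and the tree to have more than two ends. Pass to the minimal invariant subtree and suppress the vertices of degree 2. Corollary B then applies. The algebraic normal subgroup is cocompact because it acts cocompactly on the tree. ∎
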